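# The A₂ problem in several parameters and the Fefferman–Stein inequality for the strong maximal function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal powers of the rectangular $A_p$ characteristic in the strong and weak type bounds for the strong maximal function in the plane. For $p=2$ they are $1$ and $3/4$. For the $d$-fold Hilbert transform, the optimal $A_2$ power lies between $\frac32-\frac1{2d}$ and $\frac32$. Thus the linear $A_2$ bound fails by a power for every $d\ge2$, and $3/2$ is the optimal power valid for all $d$. The upper bound also holds for all bi-parameter Journé operators. These upper bounds carry logarithmic factors. Finally, we prove the Fefferman–Stein inequality for the bi-parameter strong maximal function with an arbitrary weight.

## 1. Introduction

We work on $\mathbb R^{n_1}\times\dots\times\mathbb R^{n_d}$. A *rectangle* is a product of $d$ axis-parallel cubes, and $f_R$ is the average of $f$ on $R$. Put
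$$Mf=\sup_R|f|_R1_R,\qquad [w]_{A_p}=\sup_R w_R\,\sigma_R^{p-1},\qquad \sigma=w^{1-p'}.$$
The *optimal exponent* of an operator is the infimum of those $\alpha$ for which its weighted norm is $O([w]_{A_p}^\alpha)$. For $d=1$ it is $1/(p-1)$ for $M$ [Bu], and $1$ for Calderón–Zygmund operators when $p=2$ [Hy].

### Previous results

**Maximal function.** Iteration gives the exponent $d/(p-1)$. Luque, Pérez and Rela [LPR] asked whether Buckley's one-parameter bound persists. Lerner [Le] found planar weights with $\|M\|_{L^2(w)}\gtrsim [w]_{A_2}\sqrt{\log [w]_{A_2}}$. The best upper exponent, due to Ombrosi and Rey [OR], is
$$\frac d{p-1}-\frac{\lfloor d/2\rfloor}{2p(p-1)}.$$
For $d=p=2$ they obtain $7/4$, and $5/4$ for the weak type.

**Singular integrals.** For $d=2$, Di Plinio, Wick and Williams [DWW] obtained the exponent $\max\{3,2p'\}$. For paraproduct-free operators they obtained $3$ at $p=2$, and $2$ for $p\ge3$. For the multiple Hilbert transform $H=H_1\cdots H_d$, iteration gives the $A_2$ exponent $d$. I know of no previous lower bound on this exponent exceeding $1$.

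**The Fefferman–Stein inequality.** The inequality $\int (Mf)^pw\lesssim\int|f|^pMw$ holds for all weights when $d=1$ [FS]. For $d\ge2$ it was known for $w\in A_\infty$; see [Pe, LP]. For arbitrary planar weights it was known with a composition of two maximal operators on the right [ST]. To my knowledge the unrestricted inequality was open.

### New results

Write $X\lessapprox Y$ if $X\le C\log^C(e+[w]_{A_p})\,Y$, with $C$ independent of the weight.

**Theorem A.** Let $d=2$ and $1<p<\infty$. Then
$$\|M\|_{L^p(w)}\lessapprox [w]_{A_p}^{\frac1{p-1}},\qquad \|M\|_{L^p(w)\to L^{p,\infty}(w)}\lessapprox [w]_{A_p}^{\frac1p+\frac1{2p(p-1)}}.$$
Both exponents are optimal on $\mathbb R\times\mathbb R$.

Lerner's example shows that some logarithm is necessary in the first bound.

By a *Journé operator* we mean an operator satisfying the hypotheses of the dyadic representation theorem of Martikainen [Ma] for $d=2$, or of Ou [Ou] in general. It is *paraproduct-free* if only cancellative shifts occur in its representation. The operator $H$ has such a representation by [Pt]. Let $S$ be the $d$-parameter dyadic square function.

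**Theorem B.** For every $d$ and every paraproduct-free Journé operator $T$,
$$\|S\|_{L^2(w)}\lessapprox[w]_{A_2},\qquad \|T\|_{L^2(w)}+\|M\|_{L^2(w)}\lessapprox[w]_{A_2}^{3/2}.$$
If $d=2$, every Journé operator satisfies
$$\|T\|_{L^p(w)}\lessapprox[w]_{A_p}^{\frac32\max\{1,\frac1{p-1}\}},\qquad 1<p<\infty.$$

The exponent for $S$ is optimal, by one-parameter examples.

**Theorem C.** Let $d\ge2$. For every large $Q$ there is a weight on $\mathbb R^d$ with
$$[w]_{A_2}\le Q,\qquad \|H_1\cdots H_d\|_{L^2(w)}\ge c_d\,Q^{\frac32-\frac1{2d}}.$$

**Theorem D.** Suppose that $d=2$ and $1<p<\infty$, or that $d\ge3$ and $2d<p<\infty$. For every locally integrable $w\ge0$,
$$\int(Mf)^pw\le C\int|f|^pMw,$$
with $C$ independent of $f$ and $w$.

For fixed $d$, the exact exponent of $H$ remains open. For the double Hilbert transform it lies in $[5/4,3/2]$. The exact exponent of $M$ for $d\ge3$ also remains open.

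In [DWW] the exponent $2$ for $p\ge3$ is described as sharp, on the basis of tensor-product weights. Since $[w_1\otimes w_2]_{A_p}=[w_1]_{A_p}[w_2]_{A_p}$, those examples give only the one-parameter exponent for the rectangular characteristic. By Theorem B, the exponent $2$ is not sharp for Journé operators.

The upper bounds rest on two new tools: a counting theorem for sparse rectangles (Theorem 3.1), and a covering theorem for arbitrary weights (Theorem 6.1).

## 2. Preliminaries

In Sections 3–7 we use a finite dyadic model. Fix a dyadic rectangle and subdivide each factor $n$ times. A rectangle now means a product of the resulting cubes, of any generations $0,\dots,n$. Functions are constant on the smallest rectangles, which we identify with points. Constants never depend on $n$.

This model suffices. Replacing $f,w,\sigma$ by their averages on the smallest rectangles preserves their averages on all rectangles of the model. By Jensen's inequality, it increases neither $\int|f|^p\sigma^{1-p}$ nor the right side of Theorem D. Monotone convergence gives the estimates on a full dyadic grid, and $M$ is dominated by finitely many dyadic maximal operators.

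Let $Q=e[w]_{A_p}^{1/(p-1)}$ and $L=\log Q$. Then $\sigma_R\le Q\exp((\log\sigma)_R)$, both before and after discretization. In particular $\sigma_P\le Q(\sigma^{1/2})_P^2$, so the $L^2$ bound for $M$ gives
$$\int_R\sup_{P\subset R}\sigma_P1_P\lesssim Q\,\sigma(R).\tag{2.1}$$
The sharp reverse Hölder inequality [HP], applied to the original weight after dilating $R$ to a cube, gives
$$(\sigma^r)_R^{1/r}\le2\sigma_R,\qquad r=1+c/Q.\tag{2.2}$$
This also survives discretization.

Put $\Gamma=Q^{16}$. The average of $\log^-(\sigma/\sigma_R)$ on $R$ is at most $1+L$. Hence $\sigma_R/\Gamma\le\sigma\le\Gamma\sigma_R$ on more than three quarters of $R$. For $t\in2^{\mathbb Z}$ let $V_t=\{t/\Gamma\le\sigma\le4\Gamma t\}$. Each point lies in $O(L)$ of these sets, and
$$t\le\sigma_R\le4t\ \Longrightarrow\ (1_{V_t})_R\ge\tfrac34,\qquad (1_{V_t})_R>\tfrac14\ \Longrightarrow\ \Gamma^{-2}t\le\sigma_R\le4\Gamma^2t.\tag{2.3}$$

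An indexed family $(R^\alpha)$, with repetitions allowed, is *$\theta$-sparse* if there are disjoint sets $E^\alpha\subset R^\alpha$ with $|E^\alpha|\ge\theta|R^\alpha|$.

We use the selection of Córdoba and Fefferman [CF]. Given numbers $a_R\ge0$, run through the rectangles in decreasing order of $a_R$. Keep $R$ if at least half of it lies outside the rectangles already kept. The resulting family $\mathcal S$ is $\frac12$-sparse, and
$$\{\sup_R a_R1_R>\lambda\}\subset\{M1_{E_\lambda}\ge\tfrac12\},\qquad E_\lambda=\bigcup\{R\in\mathcal S:a_R>\lambda\}.\tag{2.4}$$
In particular $\int\sup_R a_R1_R\lesssim\sum_{\mathcal S}a_R|R|$.

A nonnegative sequence $c=(c_P)$ is *$\kappa$-Carleson* if $\sum_{P\subset O}c_P|P|\le\kappa|O|$ for all sets $O$. Equivalently,
$$\sum_P c_Pa_P|P|\le\kappa\int\sup_P a_P1_P\qquad\text{for all }a_P\ge0.$$
By Fubini's theorem, the tensor product of a $\kappa$-Carleson and a $\kappa'$-Carleson sequence is $\kappa\kappa'$-Carleson. We write $\hat c(P)=\sum_{P'\supset P}c_{P'}$, and $\delta_R$ for the unit mass at $R$.

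## 3. Counting sparse rectangles

**Theorem 3.1.** Let $(R^\alpha)$ be $\theta$-sparse. There are $1$-Carleson sequences $c^\alpha$, each supported on the subrectangles of $R^\alpha$, such that for every rectangle $P$ and every $K\ge2$,
$$\#\{\alpha:R^\alpha\supset P,\ \hat c^\alpha(P)\le K\}\lesssim_{\theta,d}K(\log K)^{C_d}.$$

*Proof.* We induct on $d$. Let $C$ be an exponent that works for fewer parameters. For $d=1$ the next paragraph is vacuous.

Fix a nonempty proper subset $A\subset\{1,\dots,d\}$. Write points as $(x,y)$ and $R^\alpha=I^\alpha\times J^\alpha$, according to $A$ and $A^c$. Let $X^\alpha$ be the set of $x\in I^\alpha$ for which the slice of $E^\alpha$ has measure at least $\frac\theta2|J^\alpha|$. Then $|X^\alpha|\ge\frac\theta2|I^\alpha|$. For each $x$, the family $(J^\alpha)_{\alpha:\,x\in X^\alpha}$ is $\frac\theta2$-sparse. Let $c^{\alpha,x}$ be the sequences supplied by the induction hypothesis, and set
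$$b^\alpha=\delta_{J^\alpha}+\frac1{|X^\alpha|}\int_{X^\alpha}c^{\alpha,x}\,dx.$$
This sequence is $2$-Carleson. For a rectangle $J$ in the $y$ variables and $k\ge1$, let
$$\mathcal F(J,k)=\{\alpha:J^\alpha\supset J,\ \hat b^\alpha(J)\le2^k\}.$$
For $\alpha\in\mathcal F(J,k)$, the set $\{x\in X^\alpha:\hat c^{\alpha,x}(J)\le2^{k+1}\}$ has measure at least $\frac\theta4|I^\alpha|$. By induction, each $x$ lies in $O(2^kk^C)$ of these sets. Hence $\sum_{\alpha\in\mathcal F(J,k)}\delta_{I^\alpha}$ is $O(2^kk^C)$-Carleson. So is
$$a^{\alpha,k}=\sum_{\beta\in\mathcal F(J^\alpha,k),\ I^\beta\subset I^\alpha}\delta_{I^\beta}.$$

Now indicate the dependence on $A$ by a subscript, and define
$$c^\alpha=\sum_{\beta:\,R^\beta\subset R^\alpha}\delta_{R^\beta}+\sum_A\Big(\delta_{I_A^\alpha}+\sum_{k\ge1}2^{-k}k^{-C-2}a_A^{\alpha,k}\Big)\otimes b_A^\alpha.$$
This sequence is $O(1)$-Carleson and supported in $R^\alpha$. Normalizing it changes only the constants in the conclusion.

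Fix $P$ and $K$. Every index to be counted satisfies $1\le\hat b_A^\alpha(P_{A^c})\le K$ for all $A$. Split these indices into $O((\log K)^{2^d})$ classes, on each of which
$$2^{k_A-1}\le\hat b_A^\alpha(P_{A^c})\le2^{k_A}\qquad\text{for all }A,$$
where $1\le k_A\lesssim\log K$.

In a given class, choose $\alpha$ whose rectangle has the largest first factor. For $\beta$ in the same class let $A=\{i:R_i^\beta\subset R_i^\alpha\}$, which contains $1$. If $A=\{1,\dots,d\}$, then $\beta$ is counted by the first sum in $\hat c^\alpha(P)$. There are at most $K$ such indices.

Otherwise $P_A\subset I^\beta\subset I^\alpha$ and $J^\beta\supset J^\alpha\supset P_{A^c}$. Also $\hat b_A^\beta(J^\alpha)\le\hat b_A^\beta(P_{A^c})\le2^{k_A}$. Thus $\beta$ is counted by $\hat a_A^{\alpha,k_A}(P_A)$. Since $\hat c^\alpha(P)\le K$ and $\hat b_A^\alpha(P_{A^c})\ge2^{k_A-1}$, this number is at most $2Kk_A^{C+2}$. Sum over $A$ and over the classes. ∎

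**Corollary 3.2.** $\displaystyle\int\sup_R\frac{|f|_R^2}{\sigma_R}1_R\lessapprox Q\int\frac{f^2}\sigma$.

*Proof.* By (2.4), it suffices to bound $\sum_{R\in\mathcal S}(\int_R|f|)^2/\sigma(R)$ for a $\frac12$-sparse family $\mathcal S$. On $R$ put $\Phi_R=2+\hat c^R$ and $\Psi_R=\Phi_R(\log\Phi_R)^{C_d+2}$. Theorem 3.1 gives $\sum_R1_R/\Psi_R\lesssim1$ pointwise.

By (2.1), $\int_R\Phi_R\sigma\lesssim Q\sigma(R)$. Duality and Doob's inequality give $\|\hat c^R\|_q\le q^d|R|^{1/q}$. Together with (2.2), this yields $\int_R\Phi_R^2\sigma\lesssim Q^{2d}\sigma(R)$.

Since $\Psi_R\lesssim L^{C}\Phi_R+Q^{-2d}\Phi_R^2$, we obtain $\int_R\Psi_R\sigma\lessapprox Q\sigma(R)$. By Cauchy–Schwarz,
$$\frac1{\sigma(R)}\Big(\int_R|f|\Big)^2\lessapprox Q\int_R\frac{f^2}{\sigma\Psi_R}.$$
Sum over $R$. ∎

## 4. A localized square function inequality

This section proves a weighted dyadic version of an inequality of Merryfield [Me].

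Let $\mathbb E_I$ and $\Delta_I$ be the usual averaging and martingale difference operators. For cubes of the last generation, put $\Delta_I=-\mathbb E_I$. This convention absorbs all boundary terms. For $A\subset\{1,\dots,d\}$ define
$$\Delta_R^Af=\prod_{k\in A}\Delta_{R_k}\prod_{k\notin A}\mathbb E_{R_k}f,\qquad D_Af(R)=\big(|\Delta_R^Af|^2\big)_R^{1/2}.$$
Note that $D_Af(R)\lesssim|f|_R$. We abbreviate $D=D_{\{1,\dots,d\}}$, $D'=D_{\{2,\dots,d\}}$ and $D_k=D_{\{k\}}$, and often omit the argument $R$.

For $g$ with values in $\mathbb R$ or $\mathbb R^2$, let $\rho_g^0=1$ and
$$\rho_g^k=\sum_{r=1}^k\ \sum_{\substack{A_1\cup\dots\cup A_r=\{1,\dots,k\}\\ A_j\ne\emptyset}}\ \prod_{j=1}^r(D_{A_j}g)^2,\qquad \rho_g=\rho_g^d.$$

**Lemma 4.1.** We have $\sum_R\rho_g(R)|R|\lesssim\int(|g|^2+|g|^{2d})$. For every set $V$ and all $a_R\ge0$,
$$\sum_R\rho_{1_V}(R)\,a_R|R|\lesssim\int_V\sup_Ra_R1_R.\tag{4.1}$$

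*Proof.* Let $G_A=(\sum_I(M\Delta_Ig)^2)^{1/2}$, where $I$ runs over the rectangles in the variables of $A$. If the sets $A_j$ cover $\{1,\dots,d\}$, then $R$ is determined by its projections $R_{A_j}$. Hence
$$\sum_R1_R\prod_j(D_{A_j}g)^2\lesssim\prod_jG_{A_j}^2.$$
The vector-valued maximal inequality and the square function inequality give $\|G_A\|_{2r}\lesssim\|g\|_{2r}$. Hölder's inequality proves the first claim.

Since $\rho_g(R)$ depends only on $g|_R$, it follows that $\sum_{R\subset O}\rho_{1_V}(R)|R|\lesssim|V\cap O|$. Apply this to the level sets of $\sup_R a_R1_R$. ∎

The next lemma concerns a single parameter. For a process $(X_i)_{i=0}^n$, set $X_{n+1}=0$ and $\nabla X_i=X_{i+1}-X_i$.

**Lemma 4.2.** Let $m$ be a martingale and $Z$ an adapted process, each with values in a Euclidean space. Let $u$ be a positive martingale and $0<s\le\frac12$. Put
$$e_i=u_i^{s-1}\Big(|\nabla m_i|^2+|m_i|^2\frac{|\nabla u_i|^2}{u_i^2}\Big),\qquad \bar B_i=u_i^{s-1}\big(|m_i|^2+\mathbb E_i|\nabla m_i|^2\big).$$
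Then
$$\sum_{i=0}^n\int|Z_i|^2e_i\lesssim s^{-2}\sum_{i=0}^n\int_{\{Z_i\ne0\}}\bar B_i\big(|\nabla Z_i|^2+|Z_i|\,|\mathbb E_i\nabla Z_i|\big).$$

*Proof.* Each cube has boundedly many children, so $|\nabla u_i|\lesssim u_i$ and $e_i\lesssim\bar B_i$. The second derivative of $B=|m|^2u^{s-1}$ in the direction $(\dot m,\dot u)$ is
$$2u^{s-1}\big|\dot m-(1-s)m\dot u/u\big|^2+s(1-s)u^{s-3}|m|^2\dot u^2\ \gtrsim\ s\,u^{s-1}\big(|\dot m|^2+|m|^2\dot u^2/u^2\big).$$
On the segment from $(m_i,u_i)$ to $(m_{i+1},u_{i+1})$ we have $u\lesssim u_i$ and $|m-m_i|\le|\nabla m_i|$. So, for $i<n$, Taylor's formula gives
$$\nabla B_i=\lambda_i+r_i,\qquad\mathbb E_i\lambda_i=0,\qquad|\lambda_i|\lesssim(B_ie_i)^{1/2},\qquad r_i\ge cs\,e_i.\tag{4.2}$$
This expansion also holds for $s=0$.

Let $Y=|Z|^2$. Where $Z_i=0$ we have $\nabla(YB)_i\ge0$. Elsewhere we write
$$\nabla(YB)_i=Y_{i+1}r_i+Y_i\lambda_i+(\lambda_i+B_i)\nabla Y_i.$$
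Integrating and telescoping gives
$$cs\sum_{i<n}\int_{\{Z_i\ne0\}}Y_{i+1}e_i\le\int Y_nB_n+\sum_{i<n}\int_{\{Z_i\ne0\}}\big(|\lambda_i||\nabla Y_i|-B_i\mathbb E_i\nabla Y_i\big).$$
Now use
$$Y_i\le2Y_{i+1}+2|\nabla Z_i|^2,\quad |\nabla Y_i|\le2|Z_i||\nabla Z_i|+|\nabla Z_i|^2,\quad -\mathbb E_i\nabla Y_i\le2|Z_i||\mathbb E_i\nabla Z_i|.$$
Let $\mathcal L$ and $\mathcal R$ be the left and right sums in the statement. The terms at time $n$ are $O(\mathcal R)$, because $\nabla Z_n=-Z_n$. We obtain $s\mathcal L\lesssim\mathcal R+(\mathcal L\mathcal R)^{1/2}$, which proves the lemma. ∎

Let $U^\eta$ denote the open $\eta$-neighbourhood of a set $U$, with $U^0=U$.

**Proposition 4.3.** Let $u>0$, $0<s\le\frac12$, $0<\eta\le1$ and $0\notin U^\eta$. For all $f$ and $g$,
$$\sum_{g_R\in U}|R|u_R^{s-1}\Big[(Df)^2+(D'f)^2\Big((D_1g)^2+\frac{(D_1u)^2}{u_R^2}\Big)\Big]\lesssim(s\eta)^{-2d}\sum_{g_R\in U^\eta}|R|\,\rho_g\,u_R^{s-1}|f|_R^2.$$

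*Proof.* For $0\le k\le d$ put
$$\Sigma_k=\sum_{g_R\in U^{k\eta/d}}|R|\,u_R^{s-1}\rho_g^k\sum_{A\supset\{k+1,\dots,d\}}(D_Af)^2.$$
We show that $\Sigma_{k-1}\lesssim(s\eta)^{-2}\Sigma_k$.

Choose a smooth $\chi$ lying between the indicators of $U^{(k-1)\eta/d}$ and $U^{k\eta/d}$, with first and second derivatives $O(\eta^{-1})$ and $O(\eta^{-2})$. Fix a cover $A_1,\dots,A_r$ occurring in $\rho_g^{k-1}$, and fix all factors of $R$ except $R_k$. Apply Lemma 4.2 in the $k$th variable to $u_R$ and
$$m=(\Delta_R^Af)_{A\supset\{k+1,\dots,d\},\ k\notin A},\qquad Z=\chi(g_R)\bigotimes_{j=1}^r\Delta_R^{A_j}g.$$
Here each $\Delta_R^Af$ and $\Delta_R^{A_j}g$ is a martingale with values in the normalized $L^2$ space of the fixed factors. It suffices to check that
$$|\nabla Z|^2+|Z||\mathbb E_i\nabla Z|\lesssim\eta^{-2}\rho_g^k.\tag{4.3}$$

At the last generation, $|\nabla Z|=|Z|$ and $\chi(g_R)\lesssim\eta^{-1}|g_R|=\eta^{-1}D_kg$. This gives (4.3) there.

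At other generations, expand $\nabla Z$ into products in which at least one factor is differenced. A differenced factor is $O(\eta^{-1}D_kg)$ or $O(D_{A_j\cup\{k\}}g)$. Thus every product is $O(\eta^{-1}(\rho_g^k)^{1/2})$. For $|Z||\mathbb E_i\nabla Z|$ there are three cases.

- If only one martingale factor is differenced, the conditional mean is zero.
- If only $\chi$ is differenced, use $|\mathbb E_i\nabla(\chi(g_R))|\lesssim\eta^{-2}(D_kg)^2$.
- If at least two factors are differenced, exchange one of them with the corresponding factor of $|Z|$. This leaves two products, each containing a differenced factor.

This proves (4.3).

In the step $k=1$, Lemma 4.2 also bounds the term containing $D_1u$. The other two terms on the left of the proposition are at most $\Sigma_0$ and $\Sigma_1$. Finally, $\Sigma_d$ is bounded by a constant times the sum on the right. ∎

## 5. Square functions and singular integrals

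Here $p=2$, and we write $[w]=[w]_{A_2}$.

Apply Proposition 4.3 with $u=\sigma$, $g=1_{V_t}$, $U=[\frac34,1]$, $\eta=\frac12$ and $s=1/(2L)$. By (2.3), $\sigma_R^s\approx t^s$ on both sides, so this factor cancels. Use (4.1), sum over $t$, and apply Corollary 3.2. The result is
$$\sum_R\frac{|R|}{\sigma_R}\Big[(Df)^2+(D'f)^2\frac{(D_1\sigma)^2}{\sigma_R^2}\Big]\lessapprox Q\int\frac{f^2}\sigma.\tag{5.1}$$
Since $w_R\le[w]/\sigma_R$, this proves the bound for $S$ in Theorem B.

For $d=2$ we also have
$$\sum_J\int\sup_I\frac{D_2f(I\times J)^2}{\sigma_{I\times J}}1_{I\times J}\lessapprox Q\int\frac{f^2}\sigma.\tag{5.2}$$
To see this, fix $J$ and use (4.2) in the first variable, with $s=0$ and the martingales generated by $\Delta_Jf$ and $\mathbb E_J\sigma$. We have $r_i\ge0$ and $\int(B_0+\sum r_i)=\int B_n$. With $B^*=\sup_iB_i$, Davis's inequality therefore gives
$$\int B^*\lesssim\int B_n+\int\Big(B^*\sum_ie_i\Big)^{1/2}.$$
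Since $e_n=2B_n$, it follows that $\int B^*\lesssim\int\sum_ie_i$. Now sum over $J$ and use (5.1).

The estimates (5.1), (5.2) and Corollary 3.2 also hold with $w$ in place of $\sigma$.

### The model operators

We use the representation theorem [Ma, Ou] in the following form; see [HPW] and [LMV, §4] for the bi-parameter model operators. The quantity $|\langle Tf,g\rangle|$ is bounded by an average over dyadic grids of a series of the forms below. The coefficients of the series decay exponentially in the complexity, that is, in the generation gaps involved.

1. *Shifts:*
$$\sum_P\frac1{|P|}\sum_{R,R'}|R||R'|\,Df(R)\,Dg(R').$$
Here $R$ and $R'$ run over the descendants of $P$ with prescribed generation gaps.

2. *Full paraproducts* ($d=2$):
$$\sum_R|R|\,b_R|f|_R\,Dg(R),\qquad\sum_R|R|\,b_R\,D_1f(R)\,D_2g(R),$$
where $(b_R^2)$ is $1$-Carleson.

3. *Partial paraproducts* ($d=2$):
$$\sum_{I,J}\sum_{J_1,J_2}\frac{|I||J_1||J_2|}{|J|}\,b_I^{J_1J_2}\,D_2f(I\times J_1)\,Dg(I\times J_2).$$
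Here $J_i$ runs over the descendants of $J$ with gap $l_i$, and each sequence $((b_I^{J_1J_2})^2)_I$ is $1$-Carleson.

The forms obtained by exchanging $f$ and $g$, or the two variables, also occur. We show that each form is $\lessapprox[w]^{3/2}\|f\|_{L^2(w)}\|g\|_{L^2(\sigma)}$, with at most polynomial growth in the complexity.

**Shifts.** By Cauchy–Schwarz,
$$\sum_R|R|Df(R)\le\sigma(P)^{1/2}\Big(\sum_R|R|\frac{Df(R)^2}{\sigma_R}\Big)^{1/2}.$$
Treat $g$ likewise. Then use $\sigma(P)w(P)\le[w]|P|^2$, Cauchy–Schwarz in $P$, and (5.1).

**Full paraproducts.** The first form is at most
$$[w]^{1/2}\Big(\sum_R|R|b_R^2\frac{|f|_R^2}{\sigma_R}\Big)^{1/2}\Big(\sum_R|R|\frac{(Dg)^2}{w_R}\Big)^{1/2}.$$
Apply Corollary 3.2 and (5.1).

By product $H^1$–BMO duality, the second form is $\lesssim\int(\sum_R(D_1f)^2(D_2g)^21_R)^{1/2}$. This is at most
$$[w]^{1/2}\int\Big(\sum_I\sup_J\frac{(D_1f)^2}{\sigma_{I\times J}}1_{I\times J}\Big)^{1/2}\Big(\sum_J\sup_I\frac{(D_2g)^2}{w_{I\times J}}1_{I\times J}\Big)^{1/2}.$$
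Apply Cauchy–Schwarz and (5.2).

**Partial paraproducts.** By Cauchy–Schwarz, the square of the form is at most
$$\Big(\sum_{I,J}\sum_{J_1}|I||J_1|\beta_I^{J_1}\frac{D_2f(I\times J_1)^2}{\sigma_{I\times J_1}}\Big)\Big(\sum_{I,J}\sum_{J_2}|I||J_2|\,\sigma_{I\times J}w_{I\times J}\frac{Dg(I\times J_2)^2}{w_{I\times J_2}}\Big),$$
where
$$\beta_I^{J_1}=\sum_{J_2}\frac{|J_2|}{|J|}(b_I^{J_1J_2})^2\frac{w_{I\times J_2}}{w_{I\times J}}.$$
By (5.1) and (5.2), it suffices to show that $(\beta_I^{J_1})_I$ is $O(L(1+l_2))$-Carleson.

Fix a cube $I_0$, and let $h_{J_2}=\sup_{I\subset I_0}1_I\,w_{I\times J_2}/w_{I\times J}$. Then $\sum_{I\subset I_0}\beta_I^{J_1}|I|$ is at most the average over $J_2$ of $\int h_{J_2}$.

For $t\in2^{\mathbb Z}$, let $O_t$ be the union of the cubes $I\subset I_0$ with $t\le w_{I\times J}<2t$. Passing to maximal cubes gives $w(O_t\times J)\le2t|O_t||J|$. By (2.3) for $w$, it also gives $\sum_t|O_t|\lesssim L|I_0|$. The weak $(1,1)$ inequality now yields
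$$\sum_{J_2}\frac{|J_2|}{|J|}|\{h_{J_2}>\lambda\}|\le\sum_t\frac{w(O_t\times J)}{\lambda t|J|}\lesssim\frac{L|I_0|}\lambda.$$
Since $h_{J_2}\le2^{n_2l_2}1_{I_0}$, integration over $1\le\lambda\le2^{n_2l_2}$ proves the claim.

This proves the $L^2$ bounds for $T$ in Theorem B.

**Other exponents.** Let $d=2$ and $p<2$. We use Rubio de Francia extrapolation together with Theorem A, which is proved independently in Section 7. Put
$$h=\sum_{k\ge0}(2\|M\|_{L^p(w)})^{-k}M^k|f|,\qquad W=h^{p-2}w.$$
Then $|f|\le h$ and $\|h\|_{L^p(w)}\le2\|f\|_{L^p(w)}$. By Hölder's inequality,
$$[W]_{A_2}\le[w]_{A_p}(2\|M\|_{L^p(w)})^{2-p}\lessapprox[w]_{A_p}^{1/(p-1)}.$$
Moreover $\int|Tf|^pw\le(\int|Tf|^2W)^{p/2}(\int h^pw)^{1-p/2}$ and $\int f^2W\le\int h^pw$. The asserted bound follows. Duality gives the case $p>2$.

## 6. A covering theorem for arbitrary weights

**Theorem 6.1.** Let $w\ge0$ be arbitrary, and let $0<\eta\le1$ and $0\notin U^\eta$. Suppose that $w_R\le\Lambda$ whenever $g_R\in U^\eta$. Then
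$$w\Big(\bigcup_{g_R\in U}R\Big)\lesssim_\eta\Lambda\sum_{g_R\in U^\eta}\rho_g(R)|R|.$$

*Proof.* Call the sum on the right $\mathcal B$, and put $U_k=U^{\eta/(k+1)}$. We construct weights $w=w^0\ge w^1\ge\cdots$ such that $(w^k)_R\le2^{-k}\Lambda$ whenever $g_R\in U_k$.

Start from $w^{k-1}$. As long as some $R$ with $g_R\in U_k$ has current average greater than $2^{-k}\Lambda$, select it and delete the current weight on $R$. Call the deleted piece $v^R$, and call the final remainder $w^k$. Then
$$\sum_Rv^R=w^{k-1}-w^k,\qquad2^{-k}\Lambda<(v^R)_R\le2^{1-k}\Lambda.$$

Let $h^R$ be a tensor product of $\pm1$-valued Haar functions on the factors of $R$. On a factor of the last generation, use the constant $1$ instead. With independent random signs $\varepsilon_R$, put $f=\sum_R\varepsilon_Rh^Rv^R$. Then $|f|\le w^{k-1}$. For every selected $R$,
$$\mathbb E_\varepsilon\, Df(R)^2\ge\mathbb E_\varepsilon\,(fh^R)_R^2\ge(v^R)_R^2\ge4^{-k}\Lambda^2.$$

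Apply Proposition 4.3 with $u=1$, $s=\frac12$, the set $U_k$, and the radius $\eta/(k(k+1))$. The enlarged set lies in $U_{k-1}$, where $|f|_R\le2^{1-k}\Lambda$. Averaging over the signs shows that the selected rectangles satisfy $\sum|R|\lesssim_\eta k^{4d}\mathcal B$. Therefore
$$\int(w^{k-1}-w^k)\lesssim_\eta2^{-k}k^{4d}\Lambda\mathcal B.$$
This is summable in $k$, and $w^k(R)\to0$ whenever $g_R\in U$. ∎

### Proof of Theorem D

Assume $w\not\equiv0$, and let $W=Mw>0$. Take $q=2d$ in general, and any $q\in(1,\frac32]$ if $d=2$. We first show that, for $0<\delta\le1$,
$$F\subset\{W\le\Lambda\}\quad\Longrightarrow\quad w\{M1_F\ge\delta\}\lesssim\Lambda\delta^{-q}|F|.\tag{6.1}$$
For dyadic $\lambda\in[\delta/2,1]$, apply Theorem 6.1 with $g=1_F/\lambda$, $U=[1,2]$ and $\eta=\frac12$. Every rectangle meeting $F$ has $w_R\le\Lambda$. So it suffices to show that $\mathcal B\lesssim\lambda^{-q}|F|$. For $q=2d$ this is Lemma 4.1.

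For $d=2$, note that
$$\rho_g\lesssim(Dg)^2+(D_1g)^2(D_2g)^2\qquad\text{whenever }|g|_R\lesssim1.\tag{6.2}$$
Let $s=q-1$, and suppose first that $g>0$. Use Lemma 4.2 twice, with $Z_i=1$ for $i\le n$. The first application is in $x$, to $m=\Delta_Jg$ and $u=\mathbb E_Jg$. The second is in $y$, to $m=u=g$. This gives
$$\sum_R|R|g_R^{s-1}\big[(Dg)^2+g_R^{-2}(D_1g)^2(D_2g)^2\big]\lesssim s^{-4}\int g^{q}.$$
Apply this to $1_F/\lambda+\epsilon$, restrict to averages comparable to $1$, and let $\epsilon\to0$. This proves (6.1).

Now take any set $E$ and $0<\delta\le1$. Put $N=\lceil2\log_2(3/\delta)\rceil$ and $\delta'=\delta/(3N)$. Define
$$E_k=E\cap\{2^{k-1}<W\le2^k\},\qquad O_k=\{M1_{E\cap\{W>2^{k+N}\}}\ge\delta/3\},$$
and $F_k=E_k\cup(O_k\cap\{W\le2^k\})$. The $L^2$ bound for $M$ gives $|O_k|\lesssim2^N|E\cap\{W>2^{k+N}\}|$. Hence $\sum_k2^k|F_k|\lesssim W(E)$.

Suppose that $E$ has density at least $\delta$ in $R$. We claim that some $F_k$ has density at least $\delta'$ in $R$. This is clear if some $E_k$ does. Otherwise, take the least $k$ for which $E\cap\{W\le2^k\}$ has density at least $\delta'$. Then $E\cap\{W\le2^{k+N}\}$ has density at most $(N+2)\delta'\le2\delta/3$. So $R\subset O_k$, and the claim follows.

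By (6.1),
$$w\{M1_E\ge\delta\}\lesssim(\delta')^{-q}\,W(E).$$
Thus $M$ is of restricted weak type from $W\,dz$ to $w\,dz$ at every exponent greater than $q$. Marcinkiewicz interpolation with $L^\infty$ completes the proof. ∎

### The bound for $M$ in Theorem B

Write $[w]=[w]_{A_2}$. Given a set $E$, let
$$E_k^+=E\cap\{w>2^{k-1}\},\qquad F_k=E\cap\{w\le2^k\}\cap\{M1_{E_k^+}\ge\tfrac14\}.$$
Suppose that $E$ has density at least $\frac12$ in $R$. Take the least $k$ for which $E\cap\{w\le2^k\}$ has density at least $\frac14$. Then $E_k^+$, and hence $F_k$, has density at least $\frac14$ in $R$.

Since $w\sigma\ge1$, any rectangle in which $F_k$ has density above $\frac18$ satisfies $w_R\le8[w]2^k$. Apply Theorem 6.1 with $g=1_{F_k}$, $U=[\frac14,1]$ and $\eta=\frac18$. This gives
$$w\{M1_E\ge\tfrac12\}\lesssim[w]\sum_k2^k|F_k|\lesssim[w]\sum_k2^k|E_k^+|\lesssim[w]\,w(E).$$
By (2.4) and Corollary 3.2,
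$$\int(Mf)^2w\lesssim[w]\sum_{R\in\mathcal S}|f|_R^2w(R)\le[w]^2\sum_{R\in\mathcal S}\frac{|f|_R^2}{\sigma_R}|R|\lessapprox[w]^3\int\frac{f^2}\sigma.\qquad∎$$

## 7. The upper bounds in Theorem A

In this section $d=2$. We need a version of Corollary 3.2 with nearly $L^1$ behaviour. The hyperbolic threshold in the next lemma is the one seen in Lerner's example [Le]. The use of products of sparse families is related to the argument of [OR].

**Lemma 7.1.** Let $X\subset I$ and $Y\subset J$ satisfy $|X|\le e^{-a}|I|$ and $|Y|\le e^{-b}|J|$, with $a,b\ge0$. If $\tau$ is a positive integer and $(1+a)(1+b)\ge CQ\tau^2$, then
$$\sigma(X\times Y)\le2^{-\tau}\sigma(I\times J).$$

*Proof.* Assume that $X$ and $Y$ are nonempty, and let $\kappa=2^{1+\max(n_1,n_2)}$. Let $\mathcal I_k$ consist of the maximal subcubes of $I$ in which $X$ has density at least $\kappa^k|X|/|I|$, and let $X_k$ be their union. Then $X_0=I$, and $X\subset X_k$ when $\kappa^k\le e^a$. Also, $X_{k+1}$ occupies at most half of each cube of $\mathcal I_k$. Define $\mathcal J_l$ and $Y_l$ likewise, and put $z(k,l)=\sigma(X_k\times Y_l)$.

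The rectangles of all the families $\mathcal I_k\times\mathcal J_l$ together form a $\frac14$-sparse family. Applying (2.1) inside each rectangle of $\mathcal I_k\times\mathcal J_l$ gives
$$\sum_{k'\ge k,\ l'\ge l}z(k',l')\lesssim Q\,z(k,l).$$
Let $\alpha=\lfloor a/(\tau\log\kappa)\rfloor$ and $\beta=\lfloor b/(\tau\log\kappa)\rfloor$. By monotonicity, the left side is at least $(\alpha+1)(\beta+1)z(k+\alpha,l+\beta)$. For $C$ large, this gives $z(k+\alpha,l+\beta)\le\frac12z(k,l)$. Iterate $\tau$ times. ∎

**Proposition 7.2.** Let $E$ be a set, $0<\delta\le1$, and $\ell=L+\log(1/\delta)$. For $t\in2^{\mathbb Z}$, let $\mathcal G_t$ be the family of rectangles with $\sigma(E\cap R)\ge\delta\sigma(R)$ and $t\le\sigma_R<2t$. Let $G_t$ be its union. Then
$$\sum_tt|G_t|\lesssim Q\ell^3\delta^{-1}\sigma(E),\qquad\sup_tt|G_t|\lesssim Q^{1/2}\ell\,\delta^{-1}\sigma(E).$$

*Proof.* **Selection.** Following Rey (see [OR, §2]), choose $\mathcal S_t\subset\mathcal G_t$ to maximize $|\bigcup\mathcal S_t|-\frac12\sum_{\mathcal S_t}|R|$. Each member has at least half its measure outside the other members. Each rectangle of $\mathcal G_t$ has at least half its measure inside $\bigcup\mathcal S_t$. Hence $t|G_t|\lesssim\sum_{\mathcal S_t}\sigma(R)$.

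Let $\mathcal S=\bigcup_t\mathcal S_t$. By the sparseness of each $\mathcal S_t$ and (2.1),
$$\sum_{P\in\mathcal S,\ P\subset R}\sigma(P)\lesssim\sum_tt\,\big|\{\sup_{P\subset R}\sigma_P1_P\ge t\}\big|\lesssim Q\sigma(R).$$
Sum this over $R\in\mathcal S$ and use Chebyshev's inequality. The members of $\mathcal S$ contained in at most $CQ$ members then carry at least half of $\sum_{\mathcal S}\sigma(R)$. Call this subfamily $\mathcal S'$.

**Good subsets.** Two intersecting rectangles that are not nested *cross*: after relabelling, $I'\subsetneq I$ and $J'\supsetneq J$. We then call $I'\times J'$ *taller* than $I\times J$.

For $R=I\times J\in\mathcal S_t$ and $x\in I$, let $N_R(x)$ count the taller rectangles $I'\times J'\in\mathcal S_t$ with $x\in I'$. Their bases $I'$ are distinct. If two bases satisfy $I''\subsetneq I'$, then the rectangle over $I''$ covers $I''\times J'$. So the smaller bases occupy at most half of any given base, and the bases occupy at most half of $I$. Therefore $|\{N_R\ge k\}|\le2^{-k}|I|$.

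Define
$$a_R(x)=1+N_R(x)+\log\max_{x\in I'\subset I}\frac{\sigma_{I'\times J}}{\sigma_R},$$
and define $b_R(y)$ symmetrically. With the weak $(1,1)$ inequality, we get $|\{a_R\ge\alpha\}|\lesssim e^{-c\alpha}|I|$. The same holds for $b_R$.

Take an integer $\tau\approx\ell$ and $K\approx Q\tau^2$, both with large constants. The set $\{a_Rb_R>K\}$ is covered by $O(\log K)$ products $\{a_R\ge\alpha\}\times\{b_R\ge\beta\}$ with $\alpha,\beta\ge1$ and $\alpha\beta\ge K/2$. By Lemma 7.1, its $\sigma$-measure is at most $\delta\sigma(R)/4$.

Remove this set from $R$. Remove also every subrectangle $I'\times J$ or $I\times J'$ whose $\sigma$-average is below $\delta\sigma_R/8$. By passing to maximal ones, these cost at most another $\delta\sigma(R)/4$. The remaining set $Z_R$ satisfies $\sigma(E\cap Z_R)\ge\delta\sigma(R)/2$. It therefore suffices to prove
$$\sum_{R\in\mathcal S_t}1_{Z_R}\le2\sqrt K,\qquad\sum_{R\in\mathcal S'}1_{Z_R}\lesssim K\log K.$$

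**Counting.** Fix $(x,y)$. The members of $\mathcal S_t$ containing this point cross pairwise. By considering the widest, at most $\alpha$ of them have $a_R(x)\le\alpha$. Similarly, at most $\beta$ have $b_R(y)\le\beta$. Since $\min(a_R,b_R)\le\sqrt K$ on $Z_R$, the first bound follows.

For the second bound, split the $R\in\mathcal S'$ with $(x,y)\in Z_R$ into $O(\log K)$ classes. In each class, $a_R(x)\le\alpha$ and $b_R(y)\le\beta$, where $\alpha\beta\le2K$. If $R'$ is taller than $R$ and both are in the class, then $P=R\cap R'$ satisfies
$$\tfrac\delta8\sigma_R\le\sigma_P\le e^\alpha\sigma_R,\qquad\tfrac\delta8\sigma_{R'}\le\sigma_P\le e^\beta\sigma_{R'}.$$
Thus the members crossing a given member involve $O(\alpha+\beta+\ell)$ values of $t$. Each value contributes at most $\min(\alpha,\beta)$ members, for a total of $O(K)$.

A class of size $m$ therefore has $O(mK)$ crossing pairs and $O(mQ)$ nested pairs. Hence $m\lesssim K$. ∎

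### Characteristic functions

Write $[w]=[w]_{A_p}$. Let $\mu=\sigma1_E$ and $\phi_R=\mu_R/\sigma_R$. For $k\ge0$ put $\delta=2^{-k}$, $\ell=L+k$, and
$$M_k\mu=\sup\{\mu_R1_R:\delta/2<\phi_R\le\delta\}.$$
We claim that
$$\|M_k\mu\|_{L^p(w)}^p\lesssim[w]\,Q\,\ell^C\min(1,\Gamma^2\delta)^{p-1}\sigma(E),\tag{7.1}$$
and that the same holds for $L^{p,\infty}(w)$ with $Q^{1/2}$ in place of $Q$.

For $\lambda\in2^{\mathbb Z}$, let $\Omega_\lambda$ be the union of the rectangles with $\lambda\le\mu_R<2\lambda$ and $\delta/2<\phi_R\le\delta$. Put
$$V=V_{\lambda/\delta},\qquad f=\mu/\lambda,\qquad g=(f,1_V),\qquad U=[1,2]\times[\tfrac34,1].$$
By (2.3), these rectangles have $g_R\in U$. If $g_R\in U^{1/8}$, then $\sigma_R\gtrsim\lambda\max(1,\Gamma^{-2}\delta^{-1})$. Since $w_R\le[w]\sigma_R^{1-p}$, Theorem 6.1 gives
$$\lambda^pw(\Omega_\lambda)\lesssim[w]\min(1,\Gamma^2\delta)^{p-1}\,\lambda\mathcal B_\lambda,\qquad\mathcal B_\lambda=\sum_{g_R\in U^{1/8}}\rho_g|R|.$$
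By (6.2), on these rectangles
$$\rho_g\lesssim(Df)^2+(D_1f)^2(D_2f)^2+(D_2f)^2(D_11_V)^2+(D_1f)^2(D_21_V)^2+\rho_{1_V}.$$

Apply Proposition 4.3 in both orders of the variables. Use $1_V$ as the cutoff function, the set $[\frac58,1]$, the radius $\frac38$, and $u=1+f$, $s=1/(2\ell)$. We have $D_jf\le D_ju$. Where $(1_V)_R>\frac14$, we have $1\le u_R\le1+4\Gamma^2/\delta$, so $u_R^s\approx1$. On the rectangles of $\mathcal B_\lambda$ we have $u_R\approx f_R\approx1$. Consequently
$$\mathcal B_\lambda\lesssim\ell^4\sum_{(1_V)_R>1/4}\rho_{1_V}|R|\frac{f_R^2}{1+f_R}.$$
In this sum $\lambda\ge\epsilon\sigma_R$, where $\epsilon=\delta/(4\Gamma^2)$. So (4.1) yields
$$\lambda\mathcal B_\lambda\lesssim\ell^4\int_V\ \sup_{(1_V)_R>1/4}\sigma_R\min(\phi_R,\phi_R^2/\epsilon)\,1_R.\tag{7.2}$$

Sum (7.2) over $\lambda$, using the $O(L)$ overlap of the sets $V$. Split the rectangles according to $2^{-j}\le\phi_R<2^{1-j}$, and apply the first bound of Proposition 7.2:
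$$\sum_\lambda\lambda\mathcal B_\lambda\lesssim\ell^5Q\,\sigma(E)\sum_{j\ge0}(L+j)^3\min(1,2^{-j}/\epsilon)\lesssim\ell^9Q\,\sigma(E).$$
For a single $\lambda$, the averages $\sigma_R$ in (7.2) occupy $O(L)$ dyadic ranges. The second bound of Proposition 7.2 then gives $\lambda\mathcal B_\lambda\lesssim\ell^7Q^{1/2}\sigma(E)$. This proves both forms of (7.1).

### General functions

Write $|f|=h\sigma$, and put $E_j=\{h>2^j\}$ and $\mu^j=\sigma1_{E_j}$. Given $R$ with $|f|_R>0$, choose $j_0$ so that $2^{j_0+1}\le|f|_R/\sigma_R<2^{j_0+2}$. Since $h\le2^{j_0}+\sum_{j\ge j_0}2^j1_{E_j}$, some $j\ge j_0$ satisfies
$$|f|_R\lesssim(1+j-j_0)^2\,2^j\mu_R^j.$$
By Chebyshev's inequality, $\mu_R^j/\sigma_R\le2^{j_0+2-j}$. So the index $k$ for which $R$ occurs in $M_k\mu^j$ satisfies $j-j_0\le k+3$. Thus
$$Mf\lesssim\sup_{j,k}\,(1+k)^2\,2^jM_k\mu^j.$$

In both $L^p$ and $L^{p,\infty}$, the $p$th power of the norm of a supremum is at most the sum of the $p$th powers of the norms. Insert (7.1). The sum over $k$ contributes $O(L^C)$, and $\sum_j2^{jp}\sigma(E_j)\lesssim\int|f|^p\sigma^{1-p}$. The strong and weak norms of $M$ are therefore $\lessapprox([w]Q)^{1/p}$ and $\lessapprox([w]Q^{1/2})^{1/p}$. These are the bounds in Theorem A. ∎

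## 8. Lower bounds

Now $d\ge2$, all factors are one-dimensional, and rectangles are arbitrary axis-parallel boxes. Functions on $\mathbb T^d$ are identified with periodic functions. The building block uses random translations, as in Stein [St].

**Lemma 8.1.** For large $N$ there are a set $F\subset\mathbb T^d$ of measure $\beta=\frac1{16}$ and bounded real functions $\mu,\nu,\omega$ with the following properties.

1. We have $|\mu|\le\nu\le\omega$, $\omega\ge1$, $\int\nu\lesssim N^{1-d}$, and $M\omega\lesssim N^d\omega$.
2. The function $\mu$ has mean zero in each variable.
3. On $F$ we have $\nu=0$, $M\omega\lesssim1$, $H\mu\gtrsim1$, and $M\nu\gtrsim1$. The last bound uses only boxes with sides at most $1$.

*Proof.* Let $\epsilon=e^{-N}$, and set
$$\psi=\frac1{2\epsilon}\big(1_{[-\epsilon,\epsilon]}-1_{[\frac12-\epsilon,\frac12+\epsilon]}\big),\qquad\mu_0=\epsilon\,\psi^{\otimes d}.$$
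The conjugate function of $\psi$ is $\gtrsim1/x$ on $[2\epsilon,\frac14]$. Hence $H\mu_0\ge c$ and $M\mu_0\ge c$ on
$$G=\{x\in[2\epsilon,\tfrac14]^d:x_1\cdots x_d\le\epsilon\},\qquad|G|\gtrsim\epsilon N^{d-1}.$$

Take $K=\lceil1/|G|\rceil$ independent uniform points $z_k$ and independent random signs. Put
$$\mu=\sum_k\pm\mu_0(\cdot-z_k),\qquad\nu=\sum_k|\mu_0(\cdot-z_k)|.$$
A given point lies in $\bigcup_k(z_k+G)$ with probability at least $\frac12$. Conditionally on this, $H\mu\ge c$ there with probability at least $\frac14$, by symmetry. Fix a choice for which both events hold on a set $F_0$ of measure at least $\frac18$.

We have $\int\nu\lesssim N^{1-d}$, $\|\nu\|_\infty\le e^{CN}$, and $|\operatorname{supp}\nu|\le K(4\epsilon)^d=o(1)$. With $r=1+1/N$, it follows that $\int\nu^r\lesssim N^{1-d}$.

Iterating the one-dimensional bounds gives $\|M\|_{L^r}\lesssim N^d$ and $\|M\|_{L^r\to L^{r,\infty}}\lesssim N^{d-1}$. Define
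$$\omega_0=\sum_{k\ge0}(2\|M\|_{L^r})^{-k}M^k\nu,\qquad\omega=1+\omega_0.$$
Then $M\omega\lesssim N^d\omega$. For $\lambda\ge1$,
$$|\{M\omega_0>\lambda\}|\lesssim\lambda^{-r}N^{(d-1)r}\int\nu^r\lesssim1/\lambda.$$
For a large constant $\lambda$, choose $F$ inside $F_0\setminus(\operatorname{supp}\nu\cup\{M\omega_0>\lambda\})$. ∎

### Optimality in Theorem A

Weights depending on one variable show that the strong type exponent is at least $1/(p-1)$ [Bu].

For the weak type, take $d=2$. Let $w=N^{2(p-1)}$ on $F$ and $w=\omega^{1-p}$ off $F$, so that $\sigma\le\omega$. On a rectangle missing $F$, the bound $M\omega\lesssim N^2\omega$ gives $w_R\sigma_R^{p-1}\lesssim N^{2(p-1)}$. On a rectangle meeting $F$, we have $\sigma_R\lesssim1$ and $w_R\le N^{2(p-1)}$. Thus $[w]_{A_p}\lesssim N^{2(p-1)}$.

For $f=\nu1_{[-1,2]^2}$ we have $\int f^pw\lesssim\int_{\mathbb T^2}\nu\lesssim N^{-1}$. On the other hand, $w\{Mf\ge c\}\gtrsim N^{2(p-1)}$. So the weak norm is $\gtrsim N^{(2p-1)/p}$, which gives the exponent $\frac1p+\frac1{2p(p-1)}$. ∎

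### Proof of Theorem C

**Step 1: a weight on a product of tori.** Let $Q=N^d$, with $N$ a large integer. Write points of $X=(\mathbb T^d)^Q$ as $\zeta=(\zeta_1,\dots,\zeta_Q)$. Let $\tau$ be the first $t$ with $\zeta_t\notin F$. Define
$$v=\beta^{t-1}\omega(\zeta_t)\quad\text{if }\tau=t,\qquad v=\beta^Q/Q\quad\text{if all }\zeta_t\in F.$$
A *test measure* fixes $\zeta_1,\dots,\zeta_{s-1}$, takes $\zeta_s$ uniform in a box $R$ (reduced mod $1$), and takes the later variables independent and Haar distributed. We claim that every test measure $\kappa$ satisfies
$$\int v\,d\kappa\int v^{-1}d\kappa\lesssim Q.\tag{8.1}$$

If one of the fixed variables lies outside $F$, then $v$ is constant. Suppose they all lie in $F$. If $R$ misses $F$, then (8.1) follows from $M\omega\lesssim Q\omega$.

If $R$ meets $F$, then $\omega_R\lesssim1$. Also $\int\omega\lesssim1$, by property 3. Conditionally on $\zeta_1,\dots,\zeta_s\in F$, the mean of $v$ is therefore $O(\beta^s)$. The mean of $v^{-1}$ is at most
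$$\sum_{t>s}\beta^{t-1-s}\beta^{1-t}+\beta^{Q-s}Q\beta^{-Q}\le2Q\beta^{-s}.$$
The part where $\zeta_s\notin F$ contributes $O(\beta^s)$ and $O(\beta^{-s})$ to the two integrals. This proves (8.1).

**Step 2: the limiting operator.** We use a lacunary substitution in the spirit of Bourgain [Bo]. Let $e(k,l)\in\{0,\dots,d-1\}$ be congruent to $k-l-1$ modulo $d$. For a large integer $\Lambda$, define $\pi_\Lambda:\mathbb T^d\to X$ by
$$(\pi_\Lambda x)_{t,k}=\sum_{l=1}^d\Lambda^{dt+e(k,l)}x_l.$$
A nontrivial character $\xi=(\xi_{t,k})$ of $X$ pulls back to the frequency with coordinates $\sum_{t,k}\xi_{t,k}\Lambda^{dt+e(k,l)}$. For large $\Lambda$ these coordinates are nonzero, and their signs depend only on the last nonzero block $\xi_t$. If that block has no zero entry, they are the signs of its entries.

Let $\hat\gamma=1_{[0,1]^d}$. It follows that there is a unimodular Fourier multiplier $\mathcal H$ on $X$ such that, for each trigonometric polynomial $\Phi$ and all large $\Lambda$,
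$$H\big(\gamma\cdot(\Phi\circ\pi_\Lambda)\big)=\gamma\cdot\big((\mathcal H\Phi)\circ\pi_\Lambda\big)\qquad\text{on }\mathbb R^d.\tag{8.2}$$
For $b$ of mean zero,
$$\mathcal H\big[P(\zeta_1,\dots,\zeta_{t-1})\,b(\zeta_t)\big]=P\cdot(\tilde Hb)(\zeta_t).$$
Here $\tilde H$ is a multiplier on $\mathbb T^d$ that agrees with $H$ on frequencies with no zero coordinate.

**Step 3: the test function.** Let $a=1_F/\beta$ and $P_t=\prod_{s\le t}a(\zeta_s)$. Then $\int P_Q^2v=1/Q$, and
$$\mathcal HP_Q=\mathcal H1+\sum_{t=1}^QP_{t-1}\,h(\zeta_t),\qquad h=\tilde H(a-1).$$
On $\{\tau=t\}$ this equals $\beta^{1-t}(h(\zeta_t)+z)$, where $z$ depends only on the earlier variables.

For every constant $z$, property 2 gives $|\int(h+z)\mu|=|\int a\,H\mu|\gtrsim1$. Moreover, $\mu$ vanishes on $F$ and $\int\mu^2/\omega\lesssim N^{1-d}$. By Cauchy–Schwarz,
$$\int_{F^c}|h+z|^2\omega\gtrsim N^{d-1}.$$
The powers of $\beta$ cancel, so each set $\{\tau=t\}$ contributes $\gtrsim N^{d-1}$ to $\int|\mathcal HP_Q|^2v$. Thus
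$$\int|\mathcal HP_Q|^2v\gtrsim QN^{d-1}=Q^{3-1/d}\int P_Q^2v.\tag{8.3}$$

**Step 4: smoothing.** The weight $v$ is bounded above and below. We may therefore keep (8.3) while replacing $P_Q$ by a trigonometric polynomial $\Phi$, and $v$ by the continuous weight $\tilde v=\exp(\varphi*\log v)$. Here $\varphi$ is a sufficiently narrow nonnegative mollifier.

Translates of test measures are test measures. By Hölder's inequality, (8.1) passes to the geometric mean $\tilde v$. By continuity it then holds for degenerate boxes too.

Put $w_\Lambda=\tilde v\circ\pi_\Lambda$. The maps $\pi_\Lambda$ equidistribute in $X$, and $\sum_{k\in\mathbb Z^d}|\gamma(x+k)|^2=1$. Hence (8.2) and (8.3) give, for large $\Lambda$,
$$\|H\|_{L^2(w_\Lambda)}\gtrsim Q^{\frac32-\frac1{2d}}.$$

**Step 5: the characteristic.** It remains to show that $\limsup_\Lambda[w_\Lambda]_{A_2}\lesssim Q$. Take any sequence of boxes $R_\Lambda$, with side lengths $r_l(\Lambda)$. Pass to a subsequence along which the image of the lower corner converges in $X$, and every $\Lambda^jr_l$ converges in $[0,\infty]$.

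Let $\theta$ be uniform on $[0,1]$. Computing Fourier coefficients shows that $(\Lambda^jr_l\theta\bmod1)_j$ converges in law to a vector with independent coordinates. A coordinate is zero, uniform on an interval, or Haar distributed, according as $\lim\Lambda^jr_l$ is zero, positive and finite, or infinite.

Add the $d$ independent contributions. Let $s$ be the first block in which a nonzero limit occurs, with $s=Q$ if there is none. In the limiting law, the blocks before $s$ are constant and those after $s$ are independent and Haar distributed. The coordinates of block $s$ are independent, and each is a sum of $d$ independent, possibly degenerate, uniform variables. The law of such a sum is at most $d$ times the uniform law on an interval.

Thus the limit of the images of normalized measure on $R_\Lambda$ is at most $d^d$ times a possibly degenerate test measure. By (8.1) and the continuity of $\tilde v^{\pm1}$,
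$$\limsup_\Lambda\,(w_\Lambda)_{R_\Lambda}(w_\Lambda^{-1})_{R_\Lambda}\lesssim Q.$$
Adjusting $N$ by a constant factor proves Theorem C. ∎

## References

- [Bo] J. Bourgain, *Some remarks on Banach spaces in which martingale difference sequences are unconditional*, Ark. Mat. 21 (1983).
- [Bu] S. Buckley, *Estimates for operator norms on weighted spaces and reverse Jensen inequalities*, Trans. Amer. Math. Soc. 340 (1993).
- [CF] A. Córdoba, R. Fefferman, *A geometric proof of the strong maximal theorem*, Ann. of Math. 102 (1975).
- [DWW] F. Di Plinio, B. D. Wick, T. Williams, *Wavelet representation of singular integral operators*, arXiv:2009.01212.
- [FS] C. Fefferman, E. M. Stein, *Some maximal inequalities*, Amer. J. Math. 93 (1971).
- [HPW] I. Holmes, S. Petermichl, B. D. Wick, *Weighted little bmo and two-weight inequalities for Journé commutators*, arXiv:1701.06526.
- [Hy] T. Hytönen, *The sharp weighted bound for general Calderón–Zygmund operators*, Ann. of Math. 175 (2012).
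- [HP] T. Hytönen, C. Pérez, *Sharp weighted bounds involving $A_\infty$*, Anal. PDE 6 (2013).
- [Le] A. K. Lerner, *Failure of the linear $A_2$ bound for the strong maximal operator*, arXiv:2609.14008.
- [LMV] K. Li, H. Martikainen, E. Vuorinen, *Bloom type inequality for bi-parameter singular integrals: efficient proof and iterated commutators*, arXiv:1806.02742.
- [LP] T. Luque, I. Parissis, *The endpoint Fefferman–Stein inequality for the strong maximal function*, J. Funct. Anal. 266 (2014).
- [LPR] T. Luque, C. Pérez, E. Rela, *Reverse Hölder property for strong weights and general measures*, J. Geom. Anal. 27 (2017).
- [Ma] H. Martikainen, *Representation of bi-parameter singular integrals by dyadic operators*, Adv. Math. 229 (2012).
- [Me] K. Merryfield, *On the area integral, Carleson measures and $H^p$ in the polydisc*, Indiana Univ. Math. J. 34 (1985).
- [OR] S. Ombrosi, G. Rey, *Improved weighted bounds for the strong maximal function*, arXiv:2609.17246.
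- [Ou] Y. Ou, *Multi-parameter singular integral operators and representation theorem*, Rev. Mat. Iberoam. 33 (2017).
- [Pe] C. Pérez, *A remark on weighted inequalities for general maximal operators*, Proc. Amer. Math. Soc. 119 (1993).
- [Pt] S. Petermichl, *Dyadic shifts and a logarithmic estimate for Hankel operators with matrix symbol*, C. R. Acad. Sci. Paris 330 (2000).
- [ST] H. Saito, H. Tanaka, *The Fefferman–Stein type inequalities for strong and directional maximal operators in the plane*, Canad. Math. Bull. 61 (2018).
- [St] E. M. Stein, *On limits of sequences of operators*, Ann. of Math. 74 (1961).
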